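\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=0.94in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\sL}{\mathscr L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Kbar}{\overline K}
\newcommand{\Acr}{A_{\mathrm{cris}}}
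\newcommand{\Bcr}{B^+_{\mathrm{cris}}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\title{HECKE SYMMETRY FORCES DELIGNE'S AXIOM\texorpdfstring{\\}{ }IN POSITIVE CHARACTERISTIC}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that two basic features of Shimura varieties modulo $p$ follow from the existence of Hecke operators alone. Let a reductive $\ell$-adic group without anisotropic adjoint factors act on a tower of smooth varieties over a finite field, with open adjoint monodromy. Then the Frobenius slopes on the adjoint local system lie in $[-1,1]$, and the closure of every Hecke orbit has dimension at least the sum of the positive slopes. The first statement is Deligne's first axiom for a Shimura datum. The second is the continuous part of the Hecke orbit conjecture, for an arbitrary tower. We assume no lift to characteristic zero, no moduli interpretation and no group over a number field. Both statements come from a theorem on $F$-isocrystals preserved by a dense family of \'etale correspondences.
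\end{abstract}

\section{Introduction}

Scholze \cite{Sch15} derived the perfectoidness of Siegel varieties from the canonical lift of Frobenius on the ordinary locus. Partofard \cite{Par26}, for proper varieties, and Nath \cite{Nat26}, for minimal compactifications, have carried this argument over to all Shimura data at large primes. In place of an abelian scheme they use the $(G,\mu)$-aperture on the integral model \cite{MY26}.

With abelian varieties gone, one restriction remains: the weights of $\mu$ on the Lie algebra must lie in $[-1,1]$. This is Deligne's first axiom. Over $\mathbb C$ it expresses Griffiths transversality. It is much less clear that it should be needed in characteristic $p$. Moduli of shtukas exist for every cocharacter, and they carry Hecke actions of groups over $\F_q(\!(t)\!)$. One could hope for equally general towers with actions of $\ell$-adic groups, which simply fail to lift. We show that the Hecke action itself imposes the axiom on Newton cocharacters.

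Let $\ell\neq p$. Let $G$ be a connected reductive group over $\Q_\ell$ such that $G^{\ad}$ has no anisotropic factor, and put $\fg=\Lie G^{\ad}$. A \emph{Hecke tower} is an $\F_q$-scheme $X_\infty$ with a right action of $G(\Q_\ell)$ satisfying two conditions:
\begin{itemize}
\item for some compact open subgroup $K_\ell$, the scheme $X_\infty$ is a pro-\'etale $K_\ell$-torsor over a smooth variety $X$;
\item the fundamental group of each geometric component of $X$ has open image in $G^{\ad}(\Q_\ell)$.
\end{itemize}
At a closed point $x$, the eigenvalues $\alpha$ of Frobenius on $\fg$ are algebraic numbers \cite{Laf02}. Fix any $p$-adic valuation $v$ of $\overline\Q\subset\overline\Q_\ell$. The \emph{slopes of $x$} are the numbers $v(\alpha)/v(\#k(x))$, counted with multiplicity.

\begin{theorem}\label{thm:tower}
Let $X_\infty\to X$ be a Hecke tower and let $x\in X(\overline\F_q)$.
\begin{enumerate}
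\item All slopes of $x$ lie in $[-1,1]$.
\item The Zariski closure of the Hecke orbit of $x$ has dimension at least the sum of the positive slopes of $x$.
\end{enumerate}
\end{theorem}

In terms of the Newton cocharacter $\nu_x$, the theorem says that $\langle\nu_x,\alpha\rangle\le1$ for every root $\alpha$, and that the orbit closure has dimension at least $\langle2\rho,\nu_x\rangle$. Both bounds are attained on the ordinary locus of a Siegel variety. Call $x$ \emph{ordinary} if its slopes are integers, not all zero.

\begin{corollary}\label{cor:ord}
The Newton cocharacter of an ordinary point of a Hecke tower is minuscule. In particular, a Hecke tower for a group of type $G_2$, $F_4$ or $E_8$ has no ordinary point.
\end{corollary}

The group action enters only through the correspondences that it provides. Let $X$ be a smooth connected variety over an algebraically closed field $k$ of characteristic $p$, and let $\cE$ be an overconvergent $F$-isocrystal or a lisse sheaf on $X$. A \emph{symmetry} of $\cE$ is a connected variety $Z$ with two \'etale maps $p_1,p_2\colon Z\to X$, not necessarily finite, such that $p_1^*\cE\simeq p_2^*\cE$. We call $\cE$ \emph{densely symmetric} if the union of the images of its symmetries is Zariski dense in $X\times X$. Write $\Lie(\cE)\subset\End(\cE)$ for the Lie algebra of its monodromy group.

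\begin{theorem}\label{thm:main}
Let $\cE$ be a densely symmetric overconvergent $F$-isocrystal on $X$, and suppose that the Lie algebra $\Lie(\cE)$ is semisimple.
\begin{enumerate}
\item The generic slopes of $\Lie(\cE)$ lie in $[-1,1]$.
\item The sum of the positive generic slopes of $\Lie(\cE)$ is at most $\dim X$.
\end{enumerate}
\end{theorem}

If the slopes are integers and equality holds in (2), we also lift the function field of $X$ canonically to characteristic zero, together with its Frobenius and all the symmetries (Corollary~\ref{cor:lift}). At the generic point, this recovers from symmetry alone the Frobenius lift on which \cite{Sch15,Par26,Nat26} are built.

We recall the closest earlier results. Without any symmetry, Drinfeld and Kedlaya \cite{DK17} bound the generic Newton cocharacter by $1$ on \emph{simple} roots. For $E_8$ this allows adjoint slopes up to $29$. Krishnamoorthy \cite{Kri22} characterizes reductions of Shimura curves by a correspondence without a core preserving a suitable local system of rank two. For Shimura varieties of Hodge type, $\langle2\rho,\nu_x\rangle$ is the dimension of the central leaf through $x$. In that case Theorem~\ref{thm:tower}(2) is the continuous part of the Hecke orbit conjecture of Chai and Oort. It was proved by Chai \cite{Cha95} for ordinary Siegel points, and by D'Addezio and van Hoften \cite{DvH} for Hodge type at odd good primes. Those proofs work inside a known deformation space, which is not available here. We use the monodromy theorems of \cite{DA23,DvH} in an essential way, but not the rigidity theorem of Chai and Oort.

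We do not prove that a Hecke tower comes from a Shimura variety or from a group over a number field. Separability of the correspondences is also essential, as the graphs of the powers of Frobenius show. The deduction of Theorem~\ref{thm:tower} from Theorem~\ref{thm:main} uses Kedlaya's theorem on crystalline companions \cite{Ked20}.

\subsection{Proof Strategy}

\medskip\noindent
\textbf{Bounded Denominators.}
We restrict $\Lie(\cE)$ to formal neighborhoods of geometric generic points. The growth of horizontal sections defines a norm that every isomorphism of such germs preserves. It follows that all these isomorphisms have uniformly bounded denominators.

\medskip\noindent
\textbf{A Formal Symmetry.}
The bound allows us to take a limit of the given correspondences, so the germs at two independent generic points are isomorphic. Comparing an isomorphism with a Galois conjugate of itself gives an automorphism of one germ, which acts with infinite order on the fiber. The model for this step is Gromov's theory of rigid geometric structures with a dense orbit \cite{Gro88}.

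\medskip\noindent
\textbf{Logarithmic Growth.}
If an automorphism $g$ of a power series ring in characteristic $p$ is tangent to the identity, then $g^{p^n}$ is the identity to order $p^n$. Hence the logarithm of our symmetry is a horizontal section with logarithmic growth of order at most one. We show that a slope greater than one is incompatible with this. The relation between slopes and growth goes back to Dwork; see \cite{CT09}.

\medskip\noindent
\textbf{Serre--Tate Coordinates.}
Once the slopes are bounded, the isocrystal defines a torsor under a pro-infinitesimal group scheme of the kind studied by Caraiani and Scholze \cite{CS17}. There are no invariant functions, and this forces the reduced subscheme of the torsor to be a torsor itself. Counting $p$-bases then gives the dimension bound.

\section{Review of Monodromy Groups and Dieudonn\'e Theory}

For a perfect field $k'$ we put $L_{k'}=W(k')[1/p]$, with $|p|=p^{-1}$.

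\subsection{Monodromy and the Slope Filtration}

The monodromy group of an $F$-isocrystal will mean the Tannaka group of the underlying isocrystal. For overconvergent $\cE$, its Lie algebra is an overconvergent sub-$F$-isocrystal $\Lie(\cE)$ of $\End(\cE)$, closed under the bracket. Its formation commutes with \'etale pullback.

It also commutes with extension of the perfect base field. Indeed, its rank is the transcendence degree of a fundamental solution matrix over the ring of overconvergent functions on an affine open. An algebraic relation over the extended ring gives one over the original ring, by applying a suitable continuous linear form to the constants.

\begin{theorem}[{\cite[Theorem 1.1.1]{DA23}, \cite[\S1.3]{DvH}}]\label{thm:mono}
Let $\cM$ be a semisimple overconvergent $F$-isocrystal with constant Newton polygon on a smooth connected variety over an algebraically closed field.
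\begin{enumerate}
\item The monodromy group $P$ of the underlying convergent isocrystal is the stabilizer of the slope filtration in the overconvergent monodromy group.
\item The monodromy group of the restriction of $\cM$ to the complete local ring at a closed point is the unipotent radical of $P$.
\end{enumerate}
\end{theorem}

\paragraph{Setup.} Until Section~\ref{sec:hecke}, let $X$ and $\cE$ be as in Theorem~\ref{thm:main}. Put $d=\dim X$ and $K=k(X)$, and let $K^s\subset\Kbar$ be separable and algebraic closures. We may shrink $X$, so we assume that $\Lie(\cE)$ has constant Newton polygon.

Let $\cM\subset\Lie(\cE)$ be the ideal generated by the part of negative slope. The Killing form makes it a direct summand, so it is overconvergent by full faithfulness \cite{Ked04}. It has the same nonzero slopes as $\Lie(\cE)$, and we may assume $\cM\ne0$. Every symmetry of $\cE$ gives an isomorphism $p_1^*\cM\simeq p_2^*\cM$ preserving the bracket.

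A geometric fiber of $\cM$ is a semisimple Lie algebra $V=\bigoplus V_\mu$, graded by slopes, with no simple factor contained in $V_0$. The Killing form pairs $V_\mu$ with $V_{-\mu}$. The grading derivation is inner, given by an element of $V_0$. The overconvergent monodromy has Lie algebra $\ad V$. By Theorem~\ref{thm:mono}, the convergent monodromy has Lie algebra $\ad V_{\le0}$, and the local monodromy group is
\[
 U=\exp(\ad\fu),\qquad \fu=V_{<0}.
\]
This remains true after any algebraically closed extension of $k$.

Let $-\lambda<0$ be the smallest slope, and let $\cS\subset\cM$ be the first step of the slope filtration. After rescaling its Frobenius, $\det\cS$ is a unit-root $F$-isocrystal. It therefore corresponds to a character
\[
 \chi\colon\pi_1(X)\longrightarrow\Z_p^\times .
\]
The grading element acts nontrivially on $\det V_{-\lambda}$, so $\det\cS$ has infinite order as an isocrystal. Hence \emph{$\chi$ has infinite image}.

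\subsection{Semiperfect Rings and Tate Modules}

We use covariant rational Dieudonn\'e modules $D(H)$, normalized so that $\Q_p/\Z_p$ has slope $0$ and $\mu_{p^\infty}$ has slope $-1$. Call a $k$-algebra \emph{regular semiperfect} if it is the quotient of a perfect ring by a regular sequence. We use the following facts.

\begin{itemize}
\item[(D1)] For regular semiperfect $T$, the Dieudonn\'e functor to $\varphi$-modules over $\Bcr(T)=\Acr(T)[1/p]$ is fully faithful up to isogeny \cite[Theorem A]{SW13}. The ring $\Acr(T)$ is $p$-torsion free, and $\Acr(T\otimes_kT')=\Acr(T)\widehat\otimes_{W(k)}\Acr(T')$.
\item[(D2)] If $H$ is a connected $p$-divisible group of dimension $e$ over $k$, then $T_pH$ is the spectrum of $k[z_1^{1/p^\infty},\dots,z_e^{1/p^\infty}]/(z_1,\dots,z_e)$. If $H_1,H_2$ are isoclinic and $\Hom(D(H_1),D(H_2))$ has negative slope, then the sheaf $\underline{\Hom}(H_1,H_2)$ is $T_pH$ for a $p$-divisible group with $D(H)=\Hom(D(H_1),D(H_2))$ \cite[\S4.1]{CS17}.
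\item[(D3)] Every closed subgroup scheme of $T_pH$ has the form $T_pH'$, with $D(H')\subset D(H)$. Indeed, its Cartier dual is a quotient of the formal group $H^\vee$, and so is $p$-divisible.
\item[(D4)] The global sections of an isocrystal on $\Spec K^s$ are the vectors in its fiber over $\Kbar$ whose two pullbacks to $\Bcr(\Kbar\otimes_{K^s}\Kbar)$ agree. This is part of Drinfeld's description of crystals on a scheme with a finite $p$-basis \cite{Dri18b}.
\end{itemize}

\section{Generic Germs and Bounded Denominators}

Shrink $X$ so that it is affine with \'etale coordinates $t_1,\dots,t_d$, and so that $\cM$ comes from a crystal which is free of rank $r$ on a formal lift of $X$. Fix a basis.

Let $k'$ be a perfect $k$-algebra and $y\in X(k')$. Put $A=W(k')[[x_1,\dots,x_d]]$. The substitution $t_i\mapsto[t_i(y)]+x_i$ pulls $\cM$ back to a module with connection $\cM_y=A[1/p]^r$, the \emph{germ} at $y$. Its fiber at the origin is the fiber $V_y$ of $\cM$. The construction is functorial in $k'$.

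\begin{definition}[Isomorphisms of germs]
An isomorphism from $\cM_y$ to $\cM_{y'}$ is a pair $(\gamma,a)$. Here $\gamma$ is a $W(k')$-automorphism of $A$ preserving the ideal $(x)$, and $a\in\GL_r(A[1/p])$ is a horizontal map $\cM_y\to\gamma^*\cM_{y'}$. We require that $a(0)$ respect Frobenius and the bracket.
\end{definition}

Suppose that $k'$ is a field. We write $|\cdot|$ for the supremum of the absolute values of the coefficients. We give $A$ the Frobenius lift $\varphi(x_i)=x_i^p$, and write $\Phi$ for the Frobenius of $\cM_y$. A horizontal map is determined by its value at the origin. Hence $a$ is an isomorphism of $F$-isocrystals with bracket, lying over the automorphism $\gamma\bmod p$ of $k'[[x]]$. By the crystal property, we may replace $\gamma$ by any other lift preserving $(x)$, without changing $|a|$ or $a(0)$. If $Y_y\in\GL_r(L_{k'}[[x]])$ is the horizontal matrix with $Y_y(0)=1$, then
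\begin{equation}\label{eq:Y}
 a\,Y_y=\gamma(Y_{y'})\,a(0).
\end{equation}

Let $\eta\in X(\Kbar)$ be the geometric generic point. A \emph{generic germ} is the germ at $j(\eta)$ for a given $k$-embedding $j$ of $\Kbar$ into an algebraically closed field $k'$. It is obtained from $\cM_\eta$ by applying $j$ to all coefficients.

From now on $V$ denotes the $L_k$-span of the vectors $w\in V_\eta$ with $\Phi^mw=p^nw$ for some $m>0$ and $n$. By Dieudonn\'e--Manin, $j$ identifies the fiber of a generic germ with $V\otimes L_{k'}$, and Frobenius-equivariant maps between such fibers preserve $V$. Thus, for an isomorphism of generic germs, $a(0)$ lies in the $p$-adic Lie group $J$ of automorphisms of $V$ respecting $\Phi$ and the bracket.

\begin{lemma}[The growth norm]\label{lem:compact}
There is a compact subgroup $J_0\subset J$ which contains $a(0)$ for every isomorphism $(\gamma,a)$ of generic germs.
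\end{lemma}
\begin{proof}
Put $N=(\fu/[\fu,\fu])^\vee$. A generic germ has monodromy group $U$. A nonzero element of $N\otimes L_{k'}$ therefore defines a nonsplit extension of the trivial connection by itself. This gives an injection
\[
 N\otimes L_{k'}\hookrightarrow
 \{f\in L_{k'}[[x]] : df\text{ has bounded coefficients}\}\big/A[1/p].
\]
It is compatible with Frobenius, with the embeddings $j$, and with isomorphisms of germs.

Let $|f|_\rho$ be the Gauss norm of radius $\rho<1$. On the part of $N\otimes L_{k'}$ of slope $\mu>0$, put
\[
 \|f\|=\limsup_{\rho\to1}\ |f|_\rho\,(\log1/\rho)^\mu .
\]
This is unchanged by adding a bounded function. Suppose that $f$ represents a nonzero class with $\varphi^mf-p^{m\mu}f$ bounded. Then $|f|_\rho\to\infty$, so $|f|_{\rho^{p^m}}=p^{-m\mu}|f|_\rho$ for $\rho$ near $1$. Hence $0<\|f\|<\infty$.

Such classes span the slope $\mu$ part, so $\|\cdot\|$ is a finite seminorm. Its kernel is Frobenius-stable and contains no such class, so it is zero. Taking the maximum over the slopes gives a norm on $N$ which does not depend on $j$. Every $\gamma$ preserves the Gauss norms. Thus $a(0)$ lies in the stabilizer $J_0\subset J$ of this norm.

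It remains to see that the closed subgroup $J_0$ is bounded. Let $M$ be the reductive group of automorphisms of the graded Lie algebra $V$, with Lie algebra $V_0$. An $M$-stable complement to $[\fu,\fu]$ generates $\fu$. So an element of $V_0$ acting trivially on $N$ centralizes $V_{<0}$, and by duality $V_{>0}$. These two spaces generate an ideal which meets every simple factor, so they generate $V$, and the element is zero. Hence $M\to\GL(N)$ has finite kernel. It is then a finite morphism, and preimages of bounded sets are bounded.
\end{proof}

\begin{proposition}[Uniform bound]\label{prop:bound}
There is a constant $C$ such that $|a|\le C$ for every isomorphism $(\gamma,a)$ of generic germs.
\end{proposition}
\begin{proof}
The group $U$ acts trivially on the graded object of the slope filtration. A homogeneous basis of $V$ therefore extends to a horizontal basis of $\gr\cM_y$, for every generic germ. In these bases $\gr(a)$ is the constant matrix $a(0)$, which is bounded by Lemma~\ref{lem:compact}.

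Let $\Omega$ be an algebraic closure of the fraction field of $k'[[x]]$. The map $A\to W(\Omega)$ with $x_i\mapsto[x_i]$ is isometric and commutes with Frobenius. Over $L_\Omega$ the slope filtrations of $\cM_y$ and $\gamma^*\cM_{y'}$ have unique Frobenius-stable splittings. So the horizontal bases lift to bases, with matrices $c,c'\in\GL_r(L_\Omega)$, and
\[
 a=c'\cdot\gr(a)\cdot c^{-1}.
\]
On each side, the lattice and the lifted basis are obtained by a field extension from those of $\cM_\eta$ at the geometric generic point of $\Spec\Kbar[[x]]$. Thus $|c^{-1}|$ and $|c'|$ depend only on $\cM_\eta$.
\end{proof}

\section{From Correspondences to a Formal Symmetry}

\begin{lemma}[Independent generic points]\label{lem:indep}
There are an algebraically closed field $k'$ and a point $(y,y')\in(X\times X)(k')$, lying over the generic point of $X\times X$, such that $\cM_y\simeq\cM_{y'}$.
\end{lemma}
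\begin{proof}
Choose a set of symmetries $Z_i$ whose images are jointly dense. Let $z_i\in Z_i(k_i)$ be a geometric generic point, with images $y_i,y_i'$ in $X$. Both projections are \'etale, so they identify the formal neighborhoods of $y_i$ and $y_i'$ with that of $z_i$. This gives an isomorphism $(\gamma_i,a_i)$ from $\cM_{y_i}$ to $\cM_{y_i'}$.

By Proposition~\ref{prop:bound}, the matrices $a_i^{\pm1}$ have a common denominator. The ring $\Pi=\prod_ik_i$ is perfect, and $W(\Pi)[[x]]=\prod_iW(k_i)[[x]]$. So the pairs $(\gamma_i,a_i)$ form an isomorphism between the germs at the two $\Pi$-points $(y_i)$ and $(y'_i)$ of the affine scheme $X$.

Density means that $\mathcal O(X\times X)\to\Pi$ is injective. Choose a prime of $\Pi$ lying over $(0)$, and specialize to an algebraic closure $k'$ of its residue field.
\end{proof}

\begin{proposition}[A symmetry of one germ]\label{prop:sym}
Some generic germ $\cM_y$ has an automorphism $(\gamma,a)$ with the following properties, where $g=\gamma\bmod p$ and $\tau=a(0)$:
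\[
 g\equiv\mathrm{id}\bmod (x)^2,\qquad \tau\equiv1\bmod p^2,\qquad
 \det(\tau\,|\,V_{-\lambda})\text{ has infinite order}.
\]
\end{proposition}
\begin{proof}
Let $h=(\gamma_0,a_0)\colon\cM_y\to\cM_{y'}$ be given by Lemma~\ref{lem:indep}, and choose $c$ with $p^ca_0(0)^{\pm1}$ integral. Let $k_1\subset k'$ be the algebraic closure of $k(y')$. Then $k_1(y)$ is the function field of $X_{k_1}$. Let $k_2$ be generated over $k_1(y)$ by the linear coefficients of $\gamma_0\bmod p$ and by the first $2c+2$ Witt coordinates of the entries of $p^ca_0(0)$.

The field $k_2$ is finitely generated over $k_1(y)$, and $\pi_1(X_{k_1})\to\pi_1(X)$ is surjective. So the absolute Galois group of $k_2$ has open image in $\pi_1(X)$. Since $\chi$ has infinite image, there is an automorphism $\sigma$ of $k'$ over $k_2$ for which $\chi(\sigma)$ has infinite order.

As $\sigma$ fixes $y$ and $y'$, the conjugate $\sigma(h)$ is another isomorphism $\cM_y\to\cM_{y'}$. Put $(\gamma,a)=h^{-1}\circ\sigma(h)$. The two congruences follow from the choice of $k_2$.

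Let $e$ and $e'$ be generators of the fibers of $\det\cS$ at $y$ and $y'$, fixed by the rescaled Frobenius. Then $h(e)\in\Q_p^\times e'$. We have $\sigma(e)=\chi(\sigma)e$, whereas $\sigma(e')=e'$ because $e'$ is defined over $k_1$. Hence $\sigma(h)(e)=\chi(\sigma)^{-1}h(e)$, and $\det(\tau\,|\,V_{-\lambda})=\chi(\sigma)^{-1}$.
\end{proof}

\section{Logarithmic Growth and the Slope Bound}

Keep the germ and the automorphism of Proposition~\ref{prop:sym}, and write $Y=Y_y$. The matrix $s=\log\tau$ is a derivation of $V_y$ commuting with $\Phi$. So $s=\ad w$ for a vector $w$ with $\Phi w=w$. The trace of $s$ on $V_{-\lambda}$ is nonzero, and therefore
\begin{equation}\label{eq:nonzero}
 [w,V_{-\lambda}]\ne0 .
\end{equation}
Let $\tilde w=Yw\in L_{k'}[[x]]^r$ be the horizontal section through $w$. It satisfies $\Phi\tilde w=\tilde w$.

\begin{lemma}[Growth of order one]\label{lem:growth}
The coefficient of $x^I$ in $\tilde w$ has absolute value $O(1+|I|)$, where $|I|$ is the total degree.
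\end{lemma}
\begin{proof}
The operator $g-1$ on $k'[[x]]$ raises the $(x)$-adic order by at least one. In characteristic $p$ we have $g^{p^n}-1=(g-1)^{p^n}$. So for every $i\ge0$, the automorphism $g^{ip^n}$ has a lift to $A$ which is the identity modulo $(x)^{p^n+1}$.

Apply \eqref{eq:Y} and Proposition~\ref{prop:bound} to the $ip^n$-th power of our automorphism, using this lift. We find that the coefficients of $Y\tau^{ip^n}Y^{-1}$ in degrees at most $p^n$ are bounded by $C$.

Write $\tau^{p^n}=1+p^2R$ with $R$ integral. The logarithmic series expresses $p^ns$ as a convergent series in $R$ with coefficients in $\Z_p$. By Cayley--Hamilton, $p^ns$ is a $W(k')$-linear combination of $1,R,\dots,R^{r-1}$. Thus $p^{n+2r}s$ is a $W(k')$-linear combination of the matrices $\tau^{ip^n}$ with $0\le i<r$.

It follows that the coefficients of $YsY^{-1}=\ad\tilde w$ in degrees at most $p^n$ are bounded by $Cp^{n+2r}$. The Killing form gives an $A[1/p]$-linear left inverse of $\ad\colon\cM_y\to\End(\cM_y)$, which transfers the estimate to $\tilde w$.
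\end{proof}

\begin{lemma}[A bounded relation]\label{lem:retract}
If $\lambda>1$, there is an $A[1/p]$-linear retraction $\pi\colon\cM_y\to\cS_y$ with $\pi(\tilde w)=0$.
\end{lemma}
\begin{proof}
The isocrystal $\cS_y$ is constant. For some $m$ it has a horizontal basis $(e_i)$ with $\Phi^me_i=p^{-m\lambda}e_i$. Choose linear forms $l_i\colon\cM_y\to A[1/p]$ with $l_i(e_j)=\delta_{ij}$. Let $\psi$ be Dwork's operator,
\[
 \psi\Bigl(\sum c_Ix^I\Bigr)=\sum\varphi^{-1}(c_{pI})x^I ,
\]
which satisfies $\psi(f_1\varphi(f_2))=\psi(f_1)f_2$. For $n$ divisible by $m$, define
\[
 \pi_n(u)=\sum_i p^{n\lambda}\,\psi^n\bigl(l_i(\Phi^nu)\bigr)\,e_i .
\]
Each $\pi_n$ is an $A[1/p]$-linear retraction onto $\cS_y$.

The matrices of $p^{n\lambda}\Phi^n$ are uniformly bounded. This can be checked over the field $L_\Omega$ in the proof of Proposition~\ref{prop:bound}, where it holds because all slopes are at least $-\lambda$. So the matrices of the $\pi_n$ have entries in $p^{-c}A$ for a single $c$. Moreover,
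\[
 \pi_n(\tilde w)=\sum_i p^{n\lambda}\,\psi^n\bigl(l_i(\tilde w)\bigr)\,e_i .
\]
By Lemma~\ref{lem:growth}, each fixed coefficient of this vector is $O(p^{n(1-\lambda)})$, and so tends to zero.

For $b\ge1$, let $\Sigma_b$ be the set of retractions $\pi$ with entries in $p^{-c}A$ such that the coefficients of $\pi(\tilde w)$ in degrees at most $b$ lie in $p^bW(k')$. These sets are nonempty and decreasing. They are cosets of closed submodules in a product of copies of $W(k')$. Such a product is linearly compact, so the $\Sigma_b$ have a common element.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Suppose $\lambda>1$, and take $\pi$ from Lemma~\ref{lem:retract}. The $A[1/p]$-linear forms on $\cM_y$ which kill $\tilde w$ form a submodule of $\cM_y^\vee$. It is stable under the connection, because $\tilde w$ is horizontal. So it is a subisocrystal, and its fiber at the origin is stable under the monodromy group $U$.

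This fiber kills $w$ and contains the coordinates of $\pi(0)$. Hence $\pi(0)([e,w])=0$ for every $e\in\fu$. For $e\in V_{-\lambda}$, the vector $[e,w]$ has slope $-\lambda$, so it is fixed by $\pi(0)$. Thus $[V_{-\lambda},w]=0$, contradicting \eqref{eq:nonzero}. We conclude that $\lambda\le1$, and the slopes are symmetric about zero.
\end{proof}

\section{Serre--Tate Coordinates and the Dimension Bound}

Let $Z$ be a symmetry. Choose an isomorphism $K^s\simeq k(Z)^s$ extending $p_1^*$. Then $p_2^*$ extends to a $k$-automorphism of $K^s$, and hence of $\Kbar$. Let $\Theta$ be the group generated by these automorphisms and by $\Gal(K^s/K)$.

\begin{lemma}[No invariants]\label{lem:inv}
Every finite $\Theta$-stable subset of $\Kbar$ is contained in $k$.
\end{lemma}
\begin{proof}
Let $u$ be an elementary symmetric function of the subset. Some power $u^{p^n}$ is separable over $K$ and Galois invariant, so it lies in $K$. It satisfies $p_1^*u^{p^n}=p_2^*u^{p^n}$ on every symmetry. By density it is constant. So the subset consists of roots of a polynomial over $k$.
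\end{proof}

\subsection{The Period Cocycle}

The ring
\[
 S=\Kbar\otimes_{K^s}\Kbar\simeq\Kbar[x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]/(x_1,\dots,x_d)
\]
is regular semiperfect, and so is the triple tensor product. Each of the two maps $\Kbar\to S$ identifies the value of $\cM$ on $\Acr(S)$ with $V\otimes_{L_k}\Bcr(S)$. The two identifications differ by an automorphism $f$, which commutes with Frobenius and satisfies the cocycle condition. It preserves the bracket and the slope filtration. It is the identity on the graded pieces, since isoclinic $F$-isocrystals are constant over $K^s$. Thus $f\in U(\Bcr(S))$.

Each generator $\theta$ of $\Theta$ comes with an isomorphism $\cM\simeq\theta^*\cM$ over $K^s$. Its fiber is the value at the origin of an isomorphism between the generic germs attached to $\mathrm{id}$ and $\theta$. By Lemma~\ref{lem:compact}, for every $\theta\in\Theta$ there is $\tau_\theta\in J_0$ with
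\begin{equation}\label{eq:equiv}
 \theta(f)=\tau_\theta f\tau_\theta^{-1}.
\end{equation}

\begin{lemma}[Nondegeneracy]\label{lem:nondeg}
If $U'\subset U$ is an algebraic subgroup over $L_k$ and $f\in U'(\Bcr(S))$, then $U'=U$.
\end{lemma}
\begin{proof}
By Chevalley's theorem, $U'$ is the stabilizer of a line in a tensor construction on $V$. Being unipotent, it fixes a generator $u$ of the line. Then $fu=u$, so by (D4) the vector $u$ comes from a global section over $K^s$. The map $\Spec\Kbar[[x]]\to X$ defining $\cM_\eta$ factors through $\Spec K^s$, by Hensel's lemma. So $u$ extends to a global section on the germ, and is fixed by its monodromy group $U$.
\end{proof}

The group $U$ acts faithfully on $V_{\le0}$, because $V_0$ contains the grading element. By Theorem~\ref{thm:main}(1), the slopes of $V_{\le0}$ lie in $[-1,0]$. For each of these slopes $\kappa$, choose a $J_0$-stable Dieudonn\'e lattice in $V_\kappa$, and let $\mathbb X_\kappa$ be the corresponding $p$-divisible group over $k$. For $\mu>0$ put
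\[
 \fa_\mu=\bigoplus_\kappa\Hom(V_\kappa,V_{\kappa-\mu}),\qquad
 \cA_\mu=\bigoplus_\kappa\underline{\Hom}(\mathbb X_\kappa,\mathbb X_{\kappa-\mu}),\qquad
 \cA=1+\bigoplus_\mu\cA_\mu .
\]
By (D2), $\cA_\mu$ is the Tate module of a connected $p$-divisible group with rational Dieudonn\'e module $\fa_\mu$. The group scheme $\cA$ is the inverse limit of its reductions $\cA(n)$ modulo $p^n$. These are finite infinitesimal group schemes, and $J_0$ acts on each through a finite group.

By (D1), the off-diagonal blocks of $f$ on $V_{\le0}$ are homomorphisms up to isogeny. Since $f$ is block triangular, we can rescale the lattices by powers of $p$ so that all blocks are homomorphisms. Then $f$ is a cocycle in $\cA(S)$. It defines an $\cA$-torsor $\mathcal P$ over $K^s$ with a $\Kbar$-point. By \eqref{eq:equiv}, each $\theta\in\Theta$ lifts to an automorphism of $\mathcal P$, compatible with an automorphism of $\cA$ coming from $J_0$. The reduced subscheme of $\mathcal P$ is $Q=\Spec K'$, for a field $K^s\subset K'\subset\Kbar$.

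\subsection{The Reduced Torsor}

\begin{proposition}[Homogeneity]\label{prop:torsor}
The scheme $Q$ is a torsor over $K^s$ under a closed subgroup scheme $\cB\subset\cA$ defined over $k$. Moreover, $f\in\cB(S)$.
\end{proposition}
\begin{proof}
The action gives an isomorphism $Q\times_k\cA\simeq Q\times_{K^s}\mathcal P$. Let $I\subset K'\otimes_k\mathcal O(\cA)$ be the ideal of $Q\times_{K^s}Q$. Let $I_n$ be its intersection with the finite-dimensional $K'$-vector space $K'\otimes_k\mathcal O(\cA(n))$.

The $J_0$-translates of $I_n$ form a finite set of subspaces. The action of $\Theta$ on coefficients permutes this set, because the lifts of $\Theta$ to $\mathcal P$ preserve $Q$. Fix a $k$-basis of $\mathcal O(\cA(n))$. The entries of the reduced echelon forms of these subspaces form a finite $\Theta$-stable set, so they lie in $k$ by Lemma~\ref{lem:inv}. Hence $I$ is defined over $k$, and it cuts out $Q\times_k\cB$ for a closed subscheme $\cB\subset\cA$.

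Thus, for any $k$-algebra $T$ and \emph{any} $z\in Q(T)$,
\[
 \cB(T)=\{b\in\cA(T): zb\in Q(T)\}.
\]
Applying this to $z$ and to $zb$ shows that $\cB(T)$ is closed under products and inverses. A point $z$ exists fpqc locally, so $\cB$ is a subgroup and $Q$ is a $\cB$-torsor. The $\Kbar$-point of $\mathcal P$ factors through $Q$, so $f\in\cB(S)$.
\end{proof}

Filter $\cB$ by the normal subgroups $\cB^{\ge\mu}=\cB\cap(1+\bigoplus_{\mu'\ge\mu}\cA_{\mu'})$. The graded pieces are closed subgroups $\cB_\mu\subset\cA_\mu$. By (D3), $\cB_\mu=T_pH_\mu$ for an isoclinic $p$-divisible group $H_\mu$. Put $\fb_\mu=D(H_\mu)\subset\fa_\mu$, so that $\dim H_\mu=\mu\dim\fb_\mu$.

\begin{lemma}[The subgroup is large]\label{lem:large}
For every $\mu>0$ we have $\ad(V_{-\mu})\subset\fb_\mu$.
\end{lemma}
\begin{proof}
Write a tilde for the tensor product of a sheaf with $\Q$. The logarithm maps $\cA$ to the nilpotent graded algebra $\bigoplus\widetilde\cA_\mu$. Commutators in $\cB$ show that $[\widetilde\cB_\mu,\widetilde\cB_{\mu'}]\subset\widetilde\cB_{\mu+\mu'}$.

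We first show that $\log\cB\subset\bigoplus\widetilde\cB_\mu$. Suppose that this holds for the components of degree less than $\mu$. By the Baker--Campbell--Hausdorff formula, the component of degree $\mu$ defines a homomorphism
\[
 c\colon\cB\longrightarrow\widetilde\cA_\mu/\widetilde\cB_\mu=T_pH\otimes\Q,
\]
where $H$ is isoclinic of slope $-\mu$. It kills $\cB^{\ge\mu}$. The quotient $\cB/\cB^{\ge\mu}$ is an iterated extension of the groups $T_pH_{\mu'}$ with $\mu'<\mu$. For these groups,
\[
 \Hom(T_pH_{\mu'},T_pH\otimes\Q)=\Hom(H_{\mu'},H)\otimes\Q=0 .
\]
So $c=0$, which completes the induction. In particular, $\log f\in\fb\otimes\Bcr(S)$, where $\fb=\bigoplus\fb_\mu$.

Next we show that $\fb$ is a Lie algebra. The universal point of $\cB_\mu$ gives a Frobenius-invariant element $\beta_\mu\in\fb_\mu\otimes\Bcr(\mathcal O(\cB_\mu))$. The smallest subspace of $\fb_\mu$ supporting it is Frobenius-stable. It is all of $\fb_\mu$, since otherwise, by (D1), the map from $T_pH_\mu$ to the Tate module of a nonzero quotient would vanish. So the coordinates of $\beta_\mu$ in a basis of $\fb_\mu$ are linearly independent over $L_k$.

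By (D1) again, the products of the coordinates of $\beta_\mu$ and $\beta_{\mu'}$ are linearly independent in $\Bcr(\mathcal O(\cB_\mu\times\cB_{\mu'}))$. The bracket $[\beta_\mu,\beta_{\mu'}]$ is supported on $\fb_{\mu+\mu'}$. Hence $[\fb_\mu,\fb_{\mu'}]\subset\fb_{\mu+\mu'}$.

Now apply Lemma~\ref{lem:nondeg} to $U'=U\cap\exp\fb$, the intersection being taken in $\GL(V_{\le0})$. It gives $\ad\fu\subset\fb$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
The quotients of $Q$ by the groups $\cB^{\ge\mu}$ are the spectra of a chain of fields from $K^s$ to $K'$. Each step $K_1\subset K_2$ is a torsor under one of the groups $T_pH_\mu$.

By (D2) and flat base change, the cotangent complex of $K_2/K_1$ is a vector space of dimension $\dim H_\mu$, placed in degree $-1$. The transitivity triangle over $\F_p$ gives an exact sequence
\[
 0\longrightarrow K_2^{\,\dim H_\mu}\longrightarrow K_2\otimes_{K_1}\Omega^1_{K_1}\longrightarrow\Omega^1_{K_2}\longrightarrow0 .
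\]
Sum over the steps and apply Lemma~\ref{lem:large}:
\begin{equation}\label{eq:count}
 d=\dim\Omega^1_{K^s}\ \ge\ \sum_{\mu>0}\dim H_\mu\ \ge\ \sum_{\mu>0}\mu\dim V_{-\mu}.
\end{equation}
The right side is the sum of the positive slopes.
\end{proof}

\begin{corollary}[Canonical lift of Frobenius]\label{cor:lift}
Suppose that the generic slopes of $\Lie(\cE)$ are integers, and that equality holds in Theorem~\ref{thm:main}(2). Then there is a Cohen ring $\mathcal C\subset W(K^s)$ for $K^s$ which is stable under $\Theta$ and under the Witt vector Frobenius.
\end{corollary}
\begin{proof}
By \eqref{eq:count}, $\cB\simeq\Z_p(1)^d$. The torsor $Q$ is given by Kummer classes $q_1,\dots,q_d\in\varprojlim_n (K^s)^\times/(K^s)^{\times p^n}$. Their $\Z_p$-span is $\Theta$-stable. Since $Q$ is the spectrum of a field, representatives of the $q_i$ form a $p$-basis of $K^s$.

Let $\mathcal C_n\subset W_n(K^s)$ be generated by $W_n((K^s)^{p^n})$ and by the Teichm\"uller lifts of representatives of the $q_i$ modulo $p^n$-th powers. This is the usual construction of a Cohen ring modulo $p^n$ from a $p$-basis \cite{Sch72}. It is stable under Frobenius and depends only on the span of the $q_i$. Take $\mathcal C=\varprojlim\mathcal C_n$.
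\end{proof}

\section{Companions and Hecke Towers}\label{sec:hecke}

Now let $k=\overline\F_q$. For a lisse $\overline\Q_\ell$-sheaf $\sL$ on a variety over $\F_q$, let $\Lie(\sL)\subset\End(\sL)$ be the lisse subsheaf given by the Lie algebra of the geometric monodromy group. Its slopes at closed points are defined as in the introduction.

\subsection{Densely Symmetric Lisse Sheaves}

\begin{theorem}[Companions]\label{thm:comp}
Let $\sL'$ be a lisse sheaf on a smooth geometrically connected variety over $\F_q$, whose arithmetic monodromy group $H$ is connected and semisimple.
\begin{enumerate}
\item The sheaf $\sL'$ is pure of weight zero, with algebraic Frobenius eigenvalues \cite{Laf02,Del12}.
\item For each embedding $\overline\Q\to\overline\Q_p$, there is a semisimple overconvergent $F$-isocrystal with the same Frobenius polynomials. It has coefficients in a finite extension of $\Q_p$, and it is unique up to isomorphism \cite{Abe18,Ked20}.
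\item Its arithmetic and geometric monodromy groups, with their tautological representations, are forms of $H$ with its tautological representation \cite{Dri18a,DA20}.
\end{enumerate}
\end{theorem}

\begin{theorem}[The $\ell$-adic form]\label{thm:ladic}
Let $\sL$ be a geometrically semisimple lisse sheaf on a smooth geometrically connected variety $X$ over $\F_q$. Suppose that it is densely symmetric on $X_k$. Then at every closed point the slopes of $\Lie(\sL)$ lie in $[-1,1]$, and the sum of the positive ones is at most $\dim X$.
\end{theorem}
\begin{proof}
Put $\sL'=\Lie(\sL)$. Its fiber is a semisimple Lie algebra \cite[1.3.9]{Del80}. Dense symmetry passes to connected finite \'etale covers, by pulling back the correspondences. After such a cover and an extension of $\F_q$, the arithmetic and geometric monodromy groups of $\sL'$ both equal the connected adjoint group $H$ of this Lie algebra.

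Let $\cE$ be the companion of $\sL'$ for an embedding inducing $v$, with coefficient field $E$. By Theorem~\ref{thm:comp}(3), for $E$ large enough, $\cE$ carries a Lie bracket and is the adjoint representation of its own monodromy group.

A symmetry of $\sL$ gives a geometric isomorphism $p_1^*\sL'\simeq p_2^*\sL'$ of sheaves of Lie algebras. There is only one such isomorphism, since an automorphism of the Lie algebra centralizing $H$ is trivial. So it descends to a finite field of definition of the correspondence. Uniqueness of companions then gives $p_1^*\cE\simeq p_2^*\cE$.

Let $\cE_k$ be the $F$-isocrystal on $X_k$ obtained by forgetting the coefficients. We have shown that it is densely symmetric. After extension of scalars, its fiber is a sum of Lie algebras indexed by the embeddings of $E$. The monodromy Lie algebra $\Lie(\cE_k)\subset\cE_k$ projects onto each summand. Hence it is semisimple, and the map
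\[
 E\otimes_{\Q_p}\Lie(\cE_k)\longrightarrow\cE_k
\]
is surjective.

The slopes of $\cE_k$ are those of $\sL'$, each repeated $[E:\Q_p]$ times. So every generic slope of $\sL'$ occurs in $\Lie(\cE_k)$ with at least the same multiplicity. Theorem~\ref{thm:main} now gives both assertions on a dense open. The Newton polygon rises under specialization with fixed endpoints, so they hold at every closed point.
\end{proof}

For example, suppose that $X$ is a curve and that the positive slopes of $\Lie(\sL)$ at some point have sum greater than one. Then the images of all the symmetries of $\sL$ lie on finitely many curves in $X\times X$.

\subsection{Closures of Hecke Orbits}

We use the following observation twice. If a vector in an algebraic representation of $G^{\ad}$ has bounded $G(\Q_\ell)$-orbit, then it is invariant. Indeed, it is fixed by every one-parameter unipotent subgroup, because a bounded polynomial is constant. These subgroups generate $G^{\ad}$, since there is no anisotropic factor.

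\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Let $\sL$ be the lisse sheaf on $X$ with fiber $\fg$. Its monodromy group is $G^{\ad}$, so it is pure by Theorem~\ref{thm:comp}(1). For $g\in G(\Q_\ell)$, the quotient $X_\infty/(K_\ell\cap gK_\ell g^{-1})$ is finite \'etale over $X$ in two ways, and the two pullbacks of $\sL$ are isomorphic.

Let $O\subset X(k)$ be the Hecke orbit of $x$. \'Etale maps are open, so the reduced closure $\overline O$ has the same preimage under the two projections of each Hecke correspondence. Its smooth locus $X'$ is therefore Hecke-stable, and so contains $O$. Let $X'_0$ be the component of $X'$ through $x$. The set $O\cap X'_0$ is dense in $X'_0$, and any two of its points are joined by a Hecke correspondence. Hence $\sL|_{X'_0}$ is densely symmetric.

For a point $\tilde y\in X_\infty(k)$ above $X'$, let $\fh(\tilde y)\subset\fg$ be the Lie algebra of the geometric monodromy of $X'$ based at $\tilde y$. By purity, $\sL|_{X'}$ is geometrically semisimple and $\fh(\tilde y)$ is semisimple \cite[3.4.1, 1.3.9]{Del80}. We have $\fh(\tilde yg)=\operatorname{Ad}(g)^{-1}\fh(\tilde y)$. As $X'$ has finitely many components, these subalgebras form finitely many $K_\ell$-orbits.

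The projector onto $\fh(\tilde y)$ defined by the Killing form therefore has bounded orbit, and so it is invariant. Thus $\fh=\fh(\tilde y)$ is an ideal. It is the same for all components of $X'$, since each of them meets $O$. Write $\fg=\fh\oplus\fh'$.

We show next that the slopes of $x$ on $\fh'$ vanish. For suitable $n$ we have $\operatorname{Frob}_q^n(\tilde y)=\tilde y\delta$ with $\delta\in K_\ell$. Let $\xi(\tilde y)$ be the $\fh'$-component of $\frac1n\log\delta$. Frobenius commutes with $G(\Q_\ell)$, so $\xi(\tilde yg)=\operatorname{Ad}(g)^{-1}\xi(\tilde y)$.

The summand of $\sL$ with fiber $\fh'$ has finite geometric monodromy on $X'$. On a finite \'etale cover of each component, it is therefore pulled back from a finite field. So the vectors $\xi(\tilde y)$ form finitely many $K_\ell$-orbits. They are then invariant, and hence zero. The eigenvalues of Frobenius on $\fh'$ are thus roots of unity.

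The nonzero slopes of $x$ are therefore those of $\Lie(\sL|_{X'_0})$, whose fiber is $\fh$. The variety $X'_0$ is defined over a finite field, and Theorem~\ref{thm:ladic} gives both assertions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ord}]
At an ordinary point, Theorem~\ref{thm:tower}(1) shows that the slopes define a nontrivial grading of $\fg\otimes\overline\Q_\ell$ with degrees in $\{-1,0,1\}$. This says that $\nu_x$ is minuscule. In types $G_2$, $F_4$ and $E_8$, every coefficient of the highest root is at least two, so no such grading exists.
\end{proof}

\begin{thebibliography}{Dri18b}
\bibitem[Abe18]{Abe18} T. Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. 31 (2018).
\bibitem[CS17]{CS17} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
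\bibitem[Cha95]{Cha95} C.-L. Chai, \emph{Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli}, Invent. Math. 121 (1995).
\bibitem[CT09]{CT09} B. Chiarellotto and N. Tsuzuki, \emph{Logarithmic growth and Frobenius filtrations for solutions of $p$-adic differential equations}, J. Inst. Math. Jussieu 8 (2009).
\bibitem[DA20]{DA20} M. D'Addezio, \emph{The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. 26 (2020).
\bibitem[DA23]{DA23} M. D'Addezio, \emph{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. 198 (2023).
\bibitem[DvH]{DvH} M. D'Addezio and P. van Hoften, \emph{Hecke orbits on Shimura varieties of Hodge type}, arXiv:2205.10344.
\bibitem[Del80]{Del80} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[Del12]{Del12} P. Deligne, \emph{Finitude de l'extension de $\Q$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie}, Mosc. Math. J. 12 (2012).
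\bibitem[Dri18a]{Dri18a} V. Drinfeld, \emph{On the pro-semisimple completion of the fundamental group of a smooth variety over a finite field}, Adv. Math. 327 (2018).
\bibitem[Dri18b]{Dri18b} V. Drinfeld, \emph{A stacky approach to crystals}, arXiv:1810.11853.
\bibitem[DK17]{DK17} V. Drinfeld and K. Kedlaya, \emph{Slopes of indecomposable $F$-isocrystals}, Pure Appl. Math. Q. 13 (2017).
\bibitem[Gro88]{Gro88} M. Gromov, \emph{Rigid transformations groups}, in G\'eom\'etrie diff\'erentielle (Paris, 1986), Hermann, 1988.
\bibitem[Ked04]{Ked04} K. Kedlaya, \emph{Full faithfulness for overconvergent $F$-isocrystals}, in Geometric Aspects of Dwork Theory, de Gruyter, 2004.
\bibitem[Ked20]{Ked20} K. Kedlaya, \emph{\'Etale and crystalline companions, II}, arXiv:2008.13053.
\bibitem[Kri22]{Kri22} R. Krishnamoorthy, \emph{Rank 2 local systems, Barsotti--Tate groups, and Shimura curves}, Algebra Number Theory 16 (2022).
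\bibitem[Laf02]{Laf02} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[MY26]{MY26} K. Madapusi and A. Youcis, \emph{On canonicity for integral models of Shimura varieties with hyperspecial level}, arXiv:2604.06442.
\bibitem[Nat26]{Nat26} A. Nath, \emph{Canonical subgroups and perfectoid Shimura varieties}, arXiv:2612.42188.
\bibitem[Par26]{Par26} A. Partofard, \emph{Perfectoidness of proper Shimura varieties with limpid integral models}, arXiv:2609.33808.
\bibitem[Sch72]{Sch72} C. Schoeller, \emph{Groupes affines, commutatifs, unipotents sur un corps non parfait}, Bull. Soc. Math. France 100 (1972).
\bibitem[Sch15]{Sch15} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[SW13]{SW13} P. Scholze and J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).
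\end{thebibliography}

\end{document}
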